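\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof.]{\noindent\textbf{#1} }{\hfill$\Box$\bigskip}
\DeclareMathOperator{\tow}{tow}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The tower height in the induced removal lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the induced removal lemma, for every graph $H$ and every $\eps>0$ there is $\delta>0$ such that a graph of order $n$ with at most $\delta n^{|H|}$ induced copies of $H$ can be freed of them by changing at most $\eps n^{2}$ pairs. We prove that, for almost every $H$, the optimal value of $1/\delta$ is a tower of twos of height
\[
\Theta(1/\eps).
\]
Thus tower-type bounds cannot be avoided in this lemma, and it is provably more costly than the ordinary removal lemma. Testing induced $H$-freeness also requires a tower-type number of queries.\medskip

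\textbf{Keywords: }\textit{induced subgraph; removal lemma; tower function; property testing; number of graphs}
\end{abstract}

\subsection*{Introduction}

Let $H$ be a graph of order $h$. In this paper a \emph{copy} of $H$ is a set of vertices inducing a graph isomorphic to $H$, and a graph with no such set is \emph{$H$-free}. A graph of order $n$ is \emph{$\eps$-far} from being $H$-free if it cannot be made $H$-free by changing the adjacency of at most $\eps n^{2}$ pairs. In 2000, Alon, Fischer, Krivelevich and Szegedy \cite{AFKS} proved the induced removal lemma.\medskip

\textbf{Theorem A }\emph{For every $H$ and $\eps>0$ there is $\delta>0$ such that every graph of sufficiently large order $n$ which is $\eps$-far from being $H$-free has more than $\delta n^{h}$ copies of $H$.}\medskip

Bollob\'{a}s and Nikiforov \cite{BN} used this result to count the graphs with few copies of $H$, and hence the graphs with large forbidden induced subgraphs. Since Theorem A rests on Szemer\'{e}di's Regularity Lemma, they asked for a proof of their count that does not. The count itself turns out to be cheap (see the first concluding remark). We answer the question that lies behind theirs: are the enormous constants of the regularity method necessary in Theorem A?

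Let $\delta_{H}(\eps)$ be the supremum of the admissible values of $\delta$ in Theorem A. Set $\tow(0)=1$, $\tow(k+1)=2^{\tow(k)}$, and $\tow(x)=\tow(\lfloor x\rfloor)$ for real $x\geq0$. The proof in \cite{AFKS} bounds $1/\delta_{H}(\eps)$ by an iterated tower function. Twelve years later, Conlon and Fox \cite{CF} obtained a single tower.\medskip

\textbf{Theorem B }\emph{For every $H$ there is $C$ such that $1/\delta_{H}(\eps)\leq\tow(\eps^{-C})$ for all sufficiently small $\eps$.}\medskip

For the ordinary removal lemma, where copies need not be induced, Fox \cite{Fox} showed that a tower of height $O(\log(1/\eps))$ suffices. Gowers \cite{Gow} proved that the Regularity Lemma itself needs a tower, but the lower bounds for removal lemmas have been far smaller. Alon and Shapira \cite{AS06} used Behrend's construction to prove $1/\delta_{H}(\eps)\geq\eps^{-c\log(1/\eps)}$ for every $H$ with at least five vertices, and we know of no larger bound for a single forbidden graph. With infinitely many forbidden graphs the dependence can be arbitrarily bad \cite{AS08}.

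We shall determine the order of the tower height for almost every $H$. The properties of $H$ that we need are the following.

\begin{definition}
\label{def}A graph $H$ of order $h$ is \emph{generic} if

(G1) every graph of order at most $19$ is an induced subgraph of $H$;

(G2) every independent set of $H$ has at most $\sqrt{h}/5000$ vertices;

(G3) whenever $U\subset V(H)$ and $|U|\geq h-\sqrt{h}$, the graph $H[U]$ is connected, and the inclusion map is its only induced embedding into $H$.
\end{definition}

The proportion of generic graphs among the labelled graphs of order $h$ tends to $1$ as $h\to\infty$ (Lemma \ref{gen}). Our main result is a lower bound for these graphs.

\begin{theorem}
\label{th1}For every generic graph $H$ there is $c=c(H)>0$ with the following property. If $\eps$ is sufficiently small and $n>n_{0}(H,\eps)$, then some graph of order $n$ is $\eps$-far from being $H$-free, and yet has at most
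\[
\frac{n^{h}}{\tow(c/\eps)}
\]
copies of $H$.
\end{theorem}

In particular, Fox's bound does not extend to induced subgraphs. The height in Theorem \ref{th1} is best possible up to a constant factor, by the following sharpening of Theorem B.

\begin{theorem}
\label{th2}For every graph $H$ and all sufficiently small $\eps$,
\[
1/\delta_{H}(\eps)\leq\tow(20/\eps).
\]
\end{theorem}

\begin{corollary}
For almost every graph $H$ there is $c>0$ such that, for all sufficiently small $\eps$,
\[
\tow(c/\eps)\leq1/\delta_{H}(\eps)\leq\tow(20/\eps).
\]
\end{corollary}

Theorem A was first proved for use in property testing. An \emph{$\eps$-tester} is a randomized algorithm which queries pairs of vertices, possibly adaptively. It must accept every $H$-free graph with probability at least $2/3$, and reject every $\eps$-far graph with probability at least $2/3$.

\begin{corollary}
\label{test}For every generic $H$ there is $c>0$ such that, for $\eps$ sufficiently small, every $\eps$-tester needs at least $\tow(c/\eps)$ queries on graphs of large order.
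\end{corollary}

Here is the idea behind Theorem \ref{th1}. Forbidding induced subgraphs lets us impose rules of the form ``if these edges are present, then so is that one''. A sparse set of edges is cheap to delete, but such rules may force it back. We build a graph in levels, each containing sparse incidence graphs of an error-correcting code. The edges between consecutive levels write a codeword on each vertex of the upper level. If an incidence graph of the lower level mostly survives, then most of these codewords are unchanged outside a small common set of positions. Comparing the stored information digit by digit, the rules then restore the incidence graphs of the upper level, which are exponentially larger. Finally, we forbid the edges so restored in the last level.

Exponentially growing levels are familiar from \cite{Gow}. The codes are those of Gallager \cite{Gal}, analyzed by expansion as in \cite{SS} and by stopping sets as in \cite{Di}. The proof of Theorem \ref{th2} follows the scheme of \cite{CF}, with an entropy potential in the spirit of \cite{Fox}.

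\subsection*{Proofs}

Logarithms without a base are natural. We write $d(A,B)$ for the proportion of pairs in $A\times B$ that are edges. A pair $(A,B)$ is \emph{$\eta$-regular} if $|d(A',B')-d(A,B)|\leq\eta$ whenever $A'\subset A$, $B'\subset B$, $|A'|\geq\eta|A|$ and $|B'|\geq\eta|B|$. A \emph{cylinder} is a product $A_{1}\times\cdots\times A_{k}$; it is $\eta$-regular if every two of its sides form an $\eta$-regular pair. For Theorem \ref{th2} we need a result of Duke, Lefmann and R\"{o}dl \cite{DLR}; see also \cite{CF}.\medskip

\textbf{Theorem C }\emph{Let $0<\eta<1/2$, and let $V_{1},\ldots,V_{k}$ be disjoint nonempty vertex sets in a graph. Then $V_{1}\times\cdots\times V_{k}$ can be partitioned into at most $2^{k^{2}\eta^{-6}}$ cylinders so that all but an $\eta$-fraction of its points lie in $\eta$-regular cylinders.}\medskip

The proof of Theorem \ref{th1} is self-contained. We begin with four lemmas that rest on random choice.

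\begin{lemma}
\label{gen}Almost every graph is generic.
\end{lemma}

\begin{proof}
Almost every graph of order $h$ contains all graphs of order $19$ as induced subgraphs, has independence number $O(\log h)$, and has more than $\sqrt{h}$ common neighbors for every two vertices. Only the statement about embeddings remains.

Fix $U$ and an injection $\psi:U\to V(H)$ moving exactly $a\geq1$ vertices. At least $a(|U|-2)/2$ pairs $f\subset U$ satisfy $\psi(f)\neq f$, and we can select a third of them so that the sets $\{f,\psi(f)\}$ are disjoint. Hence, for large $h$, the map $\psi$ is an induced embedding with probability at most $2^{-ah/7}$. It suffices to note that $(h+1)^{\sqrt{h}}\sum_{a\geq1}h^{2a}2^{-ah/7}=o(1)$.
\end{proof}

Put $\alpha=10^{-4}$. Given $m$, let $M=2^{m}$ and $W=[7]\times\{0,1\}^{m}$. An element $(j,u)$ of $W$ is a \emph{position}, with \emph{slot} $j$ and \emph{word} $u$. A \emph{check} is a set $C=\{(1,C_{1}),\ldots,(7,C_{7})\}$ containing one position in each slot.

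\begin{lemma}
\label{code}There are a family $\mathcal{C}$ of $5M$ checks, counted with multiplicity, and disjoint sets $P,Q\subset W$ of size $M$, such that:

(a) every position lies in exactly five checks;

(b) if $S\subset W$ and $|S|\leq\alpha M$, then at least $|S|$ checks meet $S$ in exactly one position;

(c) every subset of $P\cup Q$ has the form $E\cap(P\cup Q)$, where $E\subset W$ is a \emph{codeword}, that is, a set meeting every check in an even number of positions.
\end{lemma}

\begin{proof}
Let $\mathcal{C}$ be the union of five independent uniformly random partitions of $W$ into checks. Then (a) holds.

Fix $S$ with $1\leq s=|S|\leq\alpha M$. For each position of $S$ and each partition, reveal which of the $M$ checks of that partition contains it. Each of these $5s$ trials returns a check already seen with conditional probability at most $s/(M-s)\leq2s/M$. If $S$ violates (b), then fewer than $3s$ checks meet $S$, so more than $2s$ trials are repeats. Thus (b) fails with probability at most
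\[
\sum_{1\leq s\leq\alpha M}\binom{7M}{s}2^{5s}\left(\frac{2s}{M}\right)^{2s}\leq\sum_{s\geq1}(896e\alpha)^{s}<1.
\]

The codewords form a subspace of $\mathbb{F}_{2}^{W}$ of dimension at least $7M-5M$. Its projection to some $2M$ coordinates is therefore onto, giving (c).
\end{proof}

\begin{lemma}
\label{disp}Let $A$ and $B$ be sets of size $N\geq2$, and let $t\geq1$. There is a map $A\times B\to[t]$ taking all $t$ values on every product $A'\times B'$ whose sides have at least $K=\lceil3t\log N\rceil$ elements.
\end{lemma}

\begin{proof}
A random map fails with probability at most $tN^{2K}e^{-K^{2}/t}\leq tN^{-K}<1$.
\end{proof}

The next lemma will let us run an induction of length $m$ even after a constant proportion of the vertices has been spoiled. Let $L=m^{4}$, and let $\Lambda$ be a set of $4L$ \emph{labels}, split into \emph{classes} $\Lambda_{0},\ldots,\Lambda_{3}$ of size $L$. Given $g:\Lambda^{2}\to\{0,\ldots,m\}$, call $(\lambda,\mu,\lambda',\mu')$ a \emph{step} if $\lambda,\lambda'$ lie in different classes, $\mu,\mu'$ lie in different classes, and
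\[
g(\lambda,\mu')=g(\lambda',\mu')=g(\lambda',\mu)=g(\lambda,\mu)-1.
\]

\begin{lemma}
\label{lab}For sufficiently large $m$ there is a map $g$ such that:

(a) $g(\lambda,\mu)=0$ if and only if $\lambda$ or $\mu$ lies in $\Lambda_{0}$, and $g=m$ on $\Lambda_{3}^{2}$;

(b) if $A,B\subset\Lambda$ each omit at most $L/2$ labels, then we can delete at most $L/m$ labels from each, leaving sets $A',B'$, so that every $(\lambda,\mu)\in A'\times B'$ with $g(\lambda,\mu)>0$ extends to a step with $\lambda'\in A'$ and $\mu'\in B'$.
\end{lemma}

\begin{proof}
Take a map $\Lambda^{2}\to[m]$ from Lemma \ref{disp}, with $K=\lceil3m\log(4L)\rceil$, and overwrite the values prescribed in (a). No value changes on a pair with one label in $\Lambda_{1}\cup\Lambda_{2}$ and the other outside $\Lambda_{0}$.

Call $\lambda\in A\setminus\Lambda_{0}$ \emph{poor} if, for some $t\in[m]$ and $i\in\{1,2\}$, fewer than $(2m+1)K$ labels $\mu\in B\cap\Lambda_{i}$ satisfy $g(\lambda,\mu)=t$. If $K$ labels were poor for the same $t$ and $i$, then at least $L/2-(2m+1)K^{2}\geq K$ labels of $B\cap\Lambda_{i}$ would give the value $t$ with none of them, which is impossible. So at most $2mK\leq L/m$ labels of $A$ are poor. Define the poor labels of $B$ symmetrically, and obtain $A',B'$ by deleting the poor labels.

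Let $(\lambda,\mu)\in A'\times B'$ and $g(\lambda,\mu)=t+1$. If $t=0$, take any $\lambda'\in A\cap\Lambda_{0}$ and $\mu'\in B\cap\Lambda_{0}$. If $t\geq1$, choose $i,i'\in\{1,2\}$ with $\mu\notin\Lambda_{i}$ and $\lambda\notin\Lambda_{i'}$. At least $K$ labels $\mu'\in B'\cap\Lambda_{i}$ have $g(\lambda,\mu')=t$, and at least $K$ labels $\lambda'\in A'\cap\Lambda_{i'}$ have $g(\lambda',\mu)=t$. Some such pair has $g(\lambda',\mu')=t$ as well.
\end{proof}

\textbf{The graph $\Gamma$.} Let $m_{0}$ be a sufficiently large absolute constant, and set
\[
M_{l}=2^{m_{l}},\qquad L_{l}=m_{l}^{4},\qquad m_{l+1}=\lfloor M_{l}^{1/40}\rfloor.
\]
Since $m_{l+1}/80\geq2^{m_{l}/80}$, we have $M_{l}\geq\tow(l)$. Apply Lemmas \ref{code} and \ref{lab} with $m=m_{l}$ to obtain $W_{l},\mathcal{C}_{l},P_{l},Q_{l}$ and $\Lambda^{(l)},g_{l}$. Let $P_{-1}$ be a one-element set.

Given $k\geq1$, the graph $\Gamma$ has vertex set $V=V_{0}\cup\cdots\cup V_{k}$, where the \emph{level} $V_{l}$ is the disjoint union of
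\[
X_{l}=P_{l-1}\times\Lambda^{(l)}\times\mathcal{C}_{l}\qquad\text{and}\qquad Y_{l}=P_{l-1}\times\Lambda^{(l)}\times W_{l}.
\]
Thus $|V_{l}|=48|P_{l-1}|L_{l}M_{l}$. The first coordinate of a vertex is its \emph{seed}. Labels of class $0$, and the vertices carrying them, are called \emph{bottom}; those of class $3$ are called \emph{top}. A vertex $(\theta,\mu,w)\in Y_{l}$ has the slot of $w$. It is a \emph{$P$-vertex} if $w\in P_{l}$, and a \emph{$Q$-vertex} if $w\in Q_{l}$.

Within level $l$, join $(\theta,\lambda,C)\in X_{l}$ to $(\theta',\mu,(j,u))\in Y_{l}$ if $\theta=\theta'$ and the words $C_{j}$ and $u$ agree in their first $g_{l}(\lambda,\mu)$ digits.

Now let $l\geq1$ and $M=M_{l-1}$. An \emph{instruction} is a tuple $(\lambda,\mu,\lambda',\mu',j,b)$ consisting of a step for $g_{l}$, a slot $j$ and a digit $b\in\{0,1\}$. The number $T$ of instructions is at most $14(4L_{l})^{4}\leq m_{l}^{17}$, so $T\lceil3T\log M\rceil\leq M/4$. Take a map $\varphi_{l}$ from $P_{l-1}\times Q_{l-1}$ to the instructions, as in Lemma \ref{disp}. If $Q'\subset Q_{l-1}$ and $|Q'|\geq M/2$, then each instruction is missing from $\varphi_{l}(\{\theta\}\times Q')$ for fewer than $\lceil3T\log M\rceil$ seeds $\theta$. Hence
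\begin{equation}
\bigl|\{\theta\in P_{l-1}:\varphi_{l}(\{\theta\}\times Q')\text{ omits some instruction}\}\bigr|\leq M/4.\label{seeds}
\end{equation}

To each $w\in P_{l-1}\cup Q_{l-1}$ we assign a set $S_{w}\subset V_{l}$. For $w\in P_{l-1}$, it is the set of vertices with seed $w$. For $w\in Q_{l-1}$, we define it one seed at a time. If $\varphi_{l}(\theta,w)=(\lambda,\mu,\lambda',\mu',j,b)$ and $t=g_{l}(\lambda,\mu)$, then the members of $S_{w}$ with seed $\theta$ are
\begin{itemize}
\item the vertices $(\theta,\lambda,C)$ and $(\theta,\lambda',C)$ such that the $t$th digit of $C_{j}$ is $b$;
\item the vertices $(\theta,\mu,(j,u))$ and $(\theta,\mu',(j,u))$ such that the $t$th digit of $u$ is $b$.
\end{itemize}
For each $z\in V_{l}$, use Lemma \ref{code}(c) to choose a codeword $E_{z}\subset W_{l-1}$ whose intersection with $P_{l-1}\cup Q_{l-1}$ is $\{w:z\in S_{w}\}$. Join $z$ to $(\theta,\mu,w)\in Y_{l-1}$ if $w\in E_{z}$. The graph $\Gamma$ has no other edges.\medskip

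We say that a graph on a subset of $V$ \emph{obeys the rules} if its vertices satisfy the following conditions for every $l\in[k]$.
\begin{itemize}
\item[(R1)] If a top vertex of $X_{l-1}$ is joined to top vertices $y_{1},\ldots,y_{7}\in Y_{l-1}$ in slots $1,\ldots,7$, then every $z\in V_{l}$ has an even number of neighbors among $y_{1},\ldots,y_{7}$.

\item[(R2)] If $x\in X_{l}$ and $y\in Y_{l}$ are joined to a common $P$-vertex of $Y_{l-1}$, and $x$ or $y$ is a bottom vertex, then $xy$ is an edge.

\item[(R3)] Let $x,x'\in X_{l}$ have labels in different classes, and likewise $y,y'\in Y_{l}$. If all four are joined to a common $Q$-vertex of $Y_{l-1}$, and $xy',x'y',x'y$ are edges, then $xy$ is an edge.
\end{itemize}
An edge joining a top vertex of $X_{k}$ to a top vertex of $Y_{k}$ is called \emph{final}.

\begin{lemma}
\label{obey}The graph $\Gamma$ obeys the rules. Each top vertex of $Y_{k}$ is joined to at most a $1/M_{k}$ fraction of the top vertices of $X_{k}$.
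\end{lemma}

\begin{proof}
Two top vertices $(\theta,\lambda,C)$ and $(\theta',\mu,w)$ of one level are joined exactly when $\theta=\theta'$ and $w\in C$. With Lemma \ref{code}(a), this gives the second assertion. It also gives (R1), since $E_{z}$ is a codeword. In (R2) the vertices $x,y$ have the same seed, and no digits are compared.

In (R3) the four vertices lie in one set $S_{w}$ and have a common seed $\theta$. Let $j,b,t$ be as in the definition of $S_{w}$. On each of the four pairs of labels, $g_{l}$ equals $t-1$ or $t$. The three given edges show that the four words in slot $j$ agree in their first $t-1$ digits, and all four have $t$th digit $b$. So $xy$ is an edge.
\end{proof}

The next lemma is the heart of the proof. It shows that the final edges, rare as they are, cannot all be removed.

\begin{lemma}
\label{rob}There is $\kappa\in(0,1)$, independent of $k$, with the following property. Let $\Gamma'$ be a graph on $V'\subset V$ that obeys the rules. Suppose that $|V_{l}\setminus V'|\leq\kappa|V_{l}|$ for all $l$, and that $\Gamma'$ differs from $\Gamma[V']$ in at most $\kappa|V_{l}||V_{l'}|$ pairs between $V_{l}$ and $V_{l'}$ whenever $|l-l'|\leq1$. Then $\Gamma'$ has a final edge.
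\end{lemma}

\begin{proof}
Put $\beta=1152\kappa/\alpha$. As $m_{0}$ is large, we can choose $\kappa<|V_{0}|^{-2}$ so that
\begin{equation}
35(68\beta+2/m_{0})\leq\alpha/4.\label{const}
\end{equation}

A \emph{sheet} of level $l$ is a triple $\tau=(\theta,\lambda,\mu)$ consisting of a seed and two top labels. In $\Gamma$, the vertices $x_{\tau}(C)=(\theta,\lambda,C)$ and $y_{\tau}(w)=(\theta,\mu,w)$ span the incidence graph of $\mathcal{C}_{l}$, which has $35M_{l}$ edges. A check is \emph{intact} in $\tau$ if its seven edges belong to $\Gamma'$. The sheet is \emph{sound} if all but at most $\alpha M_{l}/2$ checks are intact.

We prove by induction on $l$ that at least a quarter of the sheets of level $l$ are sound. For $l=k$ this gives a final edge. By the choice of $\kappa$, the graphs $\Gamma$ and $\Gamma'$ coincide on $V_{0}$. So let $l\geq1$, and write $M=M_{l-1}$, $m=m_{l}$ and $L=L_{l}$.\smallskip

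\emph{Choosing a sheet.} Call a pair in $V_{l-1}\times V_{l}$ \emph{damaged} if one of its vertices is outside $V'$, or if $\Gamma$ and $\Gamma'$ differ on it. There are at most $3\kappa|V_{l-1}||V_{l}|$ damaged pairs. For a sheet $\tau$ of level $l-1$ and $z\in V_{l}$, set
\[
\Delta_{z}=\{w\in W_{l-1}:(y_{\tau}(w),z)\text{ is damaged}\}.
\]
Each top vertex of $Y_{l-1}$ belongs to a $48M/|V_{l-1}|$ fraction of the sheets, so the average of $\sum_{z}|\Delta_{z}|$ over all sheets is at most $144\kappa M|V_{l}|$. By the induction hypothesis, we can fix a sound sheet $\tau$ for which this sum is at most $576\kappa M|V_{l}|$.

Call $z$ \emph{healthy} if $|\Delta_{z}|\leq\alpha M/2$. Healthy vertices lie in $V'$, and all but at most $\beta|V_{l}|$ vertices of $V_{l}$ are healthy.\smallskip

\emph{Confining the errors.} Call $S\subset W_{l-1}$ \emph{closed} if no check intact in $\tau$ meets $S$ in exactly one position. A union of closed sets is closed. By Lemma \ref{code}(b) and the soundness of $\tau$, a closed set of size at most $\alpha M$ has size at most $\alpha M/2$.

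If $z$ is healthy, then (R1), applied in both $\Gamma$ and $\Gamma'$, shows that $\Delta_{z}$ meets every intact check in an even number of positions. So $\Delta_{z}$ is closed. Adding these sets one at a time, we find that
\[
Z=\bigcup_{z\text{ healthy}}\Delta_{z}\qquad\text{satisfies}\qquad|Z|\leq\alpha M/2.
\]
For every $w\in(P_{l-1}\cup Q_{l-1})\setminus Z$, the vertex $y_{\tau}(w)$ lies in $V'$ and is joined in $\Gamma'$ to \emph{all} healthy vertices of $S_{w}$.

Call a seed $\theta\in P_{l-1}$ \emph{good} if $\theta\notin Z$ and every instruction equals $\varphi_{l}(\theta,w)$ for some $w\in Q_{l-1}\setminus Z$. By (\ref{seeds}), at least half of the seeds are good.\smallskip

\emph{Restoring the edges.} Given a seed $\theta$, a check $C\in\mathcal{C}_{l}$ and a slot $j$, write
\[
x_{\lambda}=(\theta,\lambda,C),\qquad y_{\mu}=(\theta,\mu,(j,C_{j})).
\]
Let $A=\{\lambda:x_{\lambda}\text{ is healthy}\}$ and $B=\{\mu:y_{\mu}\text{ is healthy}\}$. Let $r=8L-|A|-|B|$ be the total number of omitted labels.

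Suppose that $\theta$ is good and $r\leq L/2$, and take $A',B'$ from Lemma \ref{lab}(b). We show, by induction on $t=g_{l}(\lambda,\mu)$, that $x_{\lambda}y_{\mu}$ is an edge of $\Gamma'$ for all $(\lambda,\mu)\in A'\times B'$.

If $t=0$, both vertices are joined in $\Gamma'$ to the $P$-vertex $y_{\tau}(\theta)$, and (R2) applies. If $t>0$, take a step $(\lambda,\mu,\lambda',\mu')$ with $\lambda'\in A'$ and $\mu'\in B'$. By induction, $x_{\lambda}y_{\mu'}$, $x_{\lambda'}y_{\mu'}$ and $x_{\lambda'}y_{\mu}$ are edges of $\Gamma'$. Let $b$ be the $t$th digit of $C_{j}$, and choose $w\in Q_{l-1}\setminus Z$ with $\varphi_{l}(\theta,w)=(\lambda,\mu,\lambda',\mu',j,b)$. The four vertices are healthy members of $S_{w}$, so they are joined in $\Gamma'$ to $y_{\tau}(w)$. Now (R3) gives the edge $x_{\lambda}y_{\mu}$.\smallskip

\emph{Counting sound sheets.} It follows that, for good $\theta$, the proportion of pairs of top labels for which $x_{\lambda}y_{\mu}$ is missing from $\Gamma'$ is at most $2r/L+2/m$; this bound is trivial when $r>L/2$. By Lemma \ref{code}(a), the average of $r$ over all triples $(\theta,C,j)$ is at most
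\[
\frac{\beta|V_{l}|}{5MM_{l}}+\frac{\beta|V_{l}|}{7MM_{l}}=\left(\frac{48}{5}+\frac{48}{7}\right)\beta L<17\beta L.
\]
Over the triples with good $\theta$, the average is therefore at most $34\beta L$. By (\ref{const}), a random sheet of level $l$ with a good seed misses on average at most
\[
35M_{l}(68\beta+2/m)\leq\alpha M_{l}/4
\]
of its edges. Hence at least half of the sheets with good seeds are sound, which completes the induction.
\end{proof}

If we gave each level its own share of the $n$ vertices, only about $\eps^{-1/2}$ levels would fit. To reach $c/\eps$ levels, we let every vertex serve in many levels, while every pair of vertices serves at most once.\medskip

\begin{proof}[Proof of Theorem \ref{th1}.]
Suppose that the vertices of a graph are divided into finitely many \emph{sorts}. A \emph{pattern} is a graph $F$ whose vertices are sorts. It \emph{occurs} if there are vertices $v_{\sigma}$ of sort $\sigma$, for $\sigma\in V(F)$, such that $\sigma\mapsto v_{\sigma}$ is an induced embedding of $F$.

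Let the sort of a vertex of $V_{l}$ record $l$ modulo $3$, whether $l=k$, the class of its label, and whether it lies in $X_{l}$ or $Y_{l}$. In the latter case, record also its slot and whether it is a $P$-vertex, a $Q$-vertex or neither. There are $3\cdot2\cdot4\cdot22=528$ possible sorts, which we number $1,\ldots,528$. Write $V_{l,\sigma}$ for the set of vertices of sort $\sigma$ in $V_{l}$.

A violation of a rule involves at most nine vertices, all of different sorts. Within two consecutive levels it is recognized from their sorts and the graph they induce, and the same is true of a final edge. Hence there is a family $\mathcal{F}$ of patterns of order at most nine, independent of $k$, whose occurrences within two consecutive levels are exactly the violations and the final edges.\smallskip

\emph{Packing the levels.} Let $p>1056$ be a prime, to be chosen later, and construct $\Gamma$ with $k=p^{2}-2$. Let $N$ be a common multiple of the sizes of the nonempty sets $V_{l,\sigma}$. Take disjoint $N$-element \emph{clusters} $D(\sigma,i)$, where $\sigma\in[528]$ and $i\in\mathbb{F}_{p}$. The vertices of $D(\sigma,i)$ have sort $\sigma$.

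Let $\gamma$ generate the multiplicative group of $\mathbb{F}_{p^{2}}$, and let $\Tr$ be the trace to $\mathbb{F}_{p}$. Whenever $V_{l,\sigma}\neq\varnothing$, we say that level $l$ \emph{uses} the cluster $D(\sigma,\Tr(\gamma^{l+2\sigma}))$, and we fix a map $\pi_{l}$ from this cluster onto $V_{l,\sigma}$ with fibers of equal size. Every cluster is used by at most $p$ levels.

Moreover, two clusters of different sorts $\sigma,\sigma'$ are used by at most one pair of levels $l,l'$ with $|l-l'|\leq1$. Indeed, the sorts determine $l'-l$, and so they determine $d=l'-l+2(\sigma'-\sigma)$. As $0<|d|<p$, we have $\gamma^{d}\notin\mathbb{F}_{p}$. Therefore $x\mapsto(\Tr(x),\Tr(\gamma^{d}x))$ is injective, and the two clusters determine $l$.

If such levels $l,l'$ exist, join $z$ in the first cluster to $z'$ in the second exactly when $\pi_{l}(z)\pi_{l'}(z')$ is an edge of $\Gamma$. Put no other edges between cluster vertices.

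We must now make sure that the rules apply only to clusters used by two consecutive levels. Take $W,\mathcal{C},P$ from Lemma \ref{code}, with $528p\leq M<1056p$, and add the incidence graph on $\mathcal{C}\cup W$; call it the \emph{base}. Give every cluster a different element of $P$ as its \emph{name}, and add $k$ further vertices $u_{1},\ldots,u_{k}$, called \emph{markers}. Using Lemma \ref{code}(c), join
\begin{itemize}
\item each cluster vertex to a codeword in $W$ whose only element in $P$ is the name of its cluster;
\item each marker $u_{l}$ to a codeword in $W$ whose elements in $P$ are the names of the clusters used by level $l-1$ or level $l$.
\end{itemize}
Call the resulting graph $\Gamma^{*}$. The markers form one new sort, and the checks of the base another. The sort of a position in $W$ records its slot and, if it is a name, the sort of the cluster it names. So $\Gamma^{*}$ has at most $530+7\cdot529<5000$ sorts, each of which is an independent set.

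Let $\mathcal{F}^{*}$ consist of all patterns of the following two forms, with the unspecified adjacencies chosen in every possible way:
\begin{itemize}
\item[(F1)] a check of the base joined to seven positions, one in each slot, together with a marker or cluster vertex having an odd number of neighbors among these seven;

\item[(F2)] cluster vertices $z_{\sigma}$ forming a pattern $F\in\mathcal{F}$, a marker $u$, and, for every $\sigma\in V(F)$, a name of a cluster of sort $\sigma$ joined to both $z_{\sigma}$ and $u$.
\end{itemize}
The family $\mathcal{F}^{*}$ does not depend on $p$, and its members have order at most $19$.

No pattern of the form (F1) occurs in $\Gamma^{*}$. In an occurrence of the form (F2) with $u=u_{l}$, every $z_{\sigma}$ lies in a cluster used by level $l-1$ or $l$. So the maps $\pi_{l-1},\pi_{l}$ give an occurrence of $F$ in $\Gamma[V_{l-1}\cup V_{l}]$. By Lemma \ref{obey}, this is a final edge. Call a pair of cluster vertices \emph{rare} if $\pi_{k}$ maps it onto a final edge of $\Gamma$. We have shown that every occurrence of a member of $\mathcal{F}^{*}$ in $\Gamma^{*}$ contains a rare pair. Since the top vertices of $X_{k}$ form one sort, Lemma \ref{obey} also shows that any two clusters span at most $N^{2}/M_{k}$ rare pairs.\smallskip

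\emph{Passing to a single forbidden graph.} By (G1), for each $F\in\mathcal{F}^{*}$ we can fix an induced embedding $\iota_{F}$ of $F$ into $H$. Add to $\Gamma^{*}$ a \emph{frame} $H_{F}$, which is a new copy of the graph $H-\iota_{F}(V(F))$. For $\sigma\in V(F)$, join every vertex of sort $\sigma$ to $H_{F}$ in the way that $\iota_{F}(\sigma)$ is joined to it in $H$. Add no other edges, and call the result $G$.

We claim that every copy of $H$ in $G$ contains a rare pair. Let $\psi$ be an induced embedding of $H$ into $G$, and let $U$ be the set of vertices sent into frames. By (G2), $|U|\geq h-\sqrt{h}$. By (G3), $\psi(U)$ lies in a single frame $H_{F}$, and $\psi$ sends each vertex of $U$ to its own copy there. In particular, $U$ is disjoint from $\iota_{F}(V(F))$.

Let $v\notin U$. As $H[U\cup\{v\}]$ is connected, $\psi(v)$ has a neighbor in $H_{F}$, so its sort $\sigma$ belongs to $V(F)$. The map fixing $U$ and sending $v$ to $\iota_{F}(\sigma)$ is then an induced embedding into $H$, and (G3) gives $v=\iota_{F}(\sigma)$. Thus $\psi\circ\iota_{F}$ is an occurrence of $F$ in $\Gamma^{*}$, and the claim follows.\smallskip

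\emph{The graph of order $n$.} Define weights $\omega(v)$ on $V(G)$ by spreading weight $1/4$ evenly over each of four sets: the frame vertices, the base, the markers and the cluster vertices. For a suitable $a=a(H)$ with $0<a\leq\alpha/48$, the vertices of these four sets have weights at least
\[
a,\qquad a/p,\qquad a/p^{2},\qquad a/(pN),
\]
respectively. Let the weight of a pair $uv$ be $\omega(u)\omega(v)$. For small $\eps$, Bertrand's postulate lets us choose $p$ with
\begin{equation}
a^{2}\kappa/32\leq\eps p^{2}\leq a^{2}\kappa/8.\label{prime}
\end{equation}
Then $k\geq c/\eps$, where $c=a^{2}\kappa/40$.

For large $n$, let $G_{n}$ be a blow-up of $G$ of order $n$, in which each vertex $v$ is replaced by an independent set of size between $\omega(v)n/2$ and $2\omega(v)n$. By (G3), $H$ has no nontrivial automorphism, so a copy of $H$ meets each of these sets at most once. Hence every copy of $H$ in $G_{n}$ contains a pair lying over a rare pair. There are at most $n^{2}/M_{k}$ such pairs, so $G_{n}$ has at most $n^{h}/M_{k}\leq n^{h}/\tow(c/\eps)$ copies of $H$.\smallskip

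\emph{The graph $G_{n}$ is $\eps$-far.} Suppose that at most $\eps n^{2}$ changes make $G_{n}$ an $H$-free graph. Choose one vertex at random from each class of the blow-up. By averaging and (\ref{prime}), we obtain an $H$-free graph $G'$ on $V(G)$ such that the \emph{changed} pairs, those on which $G$ and $G'$ differ, have total weight at most
\[
4\eps\leq\frac{a^{2}\kappa}{2p^{2}}.
\]
So no pair within the union of the frames and the base is changed, and at most $\kappa N^{2}/2$ pairs of cluster vertices are changed.

Call a marker or cluster vertex $z$ \emph{lost} if it forms a changed pair with some frame vertex, or with more than $\alpha M$ positions of $W$. These pairs have total weight at least $a\omega(z)$, so the lost vertices have total weight at most $a\kappa/(2p^{2})$. Hence no marker is lost, and at most $\kappa N/(2p)$ cluster vertices are lost.

No $F\in\mathcal{F}^{*}$ occurs in $G'$ on vertices that are not lost, for the frame $H_{F}$ would complete it to a copy of $H$. Let $z$ be a marker or cluster vertex that is not lost. By the absence of (F1), the set of $w\in W$ for which $zw$ is changed meets every check evenly. This set has size at most $\alpha M$, so by Lemma \ref{code}(b) it is empty. The absence of (F2) now shows that no member of $\mathcal{F}$ occurs in $G'$ on vertices that are not lost and lie in clusters used by two consecutive levels.

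For each $l$ and $v\in V_{l}$, choose $f(v)\in\pi_{l}^{-1}(v)$ uniformly and independently. Let $V'$ be the set of $v$ for which $f(v)$ is not lost. Define $\Gamma'$ on $V'$ by joining vertices $v,v'$ of different sorts, in equal or consecutive levels, when $f(v)f(v')$ is an edge of $G'$. By the previous paragraph, $\Gamma'$ obeys the rules and has no final edge.

Let $e_{ll'}$ be the number of pairs between $V_{l}$ and $V_{l'}$ on which $\Gamma'$ and $\Gamma[V']$ differ. Each cluster is used at most $p$ times, and each pair of clusters at most once. Therefore
\[
\mathbb{E}\sum_{l}\frac{|V_{l}\setminus V'|}{|V_{l}|}\leq\frac{p}{N}\cdot\frac{\kappa N}{2p}=\frac{\kappa}{2},\qquad\mathbb{E}\sum_{l\leq l'\leq l+1}\frac{e_{ll'}}{|V_{l}||V_{l'}|}\leq\frac{1}{N^{2}}\cdot\frac{\kappa N^{2}}{2}=\frac{\kappa}{2}.
\]
For some choice of $f$ both sums are at most $\kappa$. This contradicts Lemma \ref{rob}, and Theorem \ref{th1} follows.
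\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}.]
We show that $1/\delta_{H}(5\eps)\leq\tow(4/\eps)$ for small $\eps$. Set
\[
\vartheta=\frac{(\eps/2)^{h^{2}}}{2h^{2}},\qquad R=4^{h},\qquad\zeta=\frac{2^{-R^{2}\vartheta^{-6}}}{4R},\qquad\eta=\vartheta\zeta,
\]
and let $G$ be a graph of sufficiently large order $n$.

Every large set $A\subset V(G)$ contains $h$ disjoint subsets of size at least $\zeta|A|$ that are pairwise $\vartheta$-regular, with densities all at least $1/2$ or all below $1/2$. To see this, split $A$ into $R$ almost equal parts, take the largest $\vartheta$-regular cylinder given by Theorem C, and apply Ramsey's theorem to its sides. We call these subsets the \emph{witnesses} of $A$.

Let $\phi(x)=-x\log x-(1-x)\log(1-x)$. For a partition $\Pi$ of $V(G)$, put
\[
\Phi(\Pi)=\sum_{A,B\in\Pi}\frac{|A||B|}{n^{2}}\phi(d(A,B)).
\]
Then $0\leq\Phi\leq1$, and refinement does not increase $\Phi$. Let $\Pi_{0}$ have $\lceil1/\eps\rceil$ almost equal parts. Given $\Pi_{t}$, apply Theorem C to its parts with parameter $\eta$, obtaining a family $\mathcal{K}_{t}$ of cylinders. Let $\Pi_{t+1}$ be the partition generated by the sides of all these cylinders. Thus
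\[
|\Pi_{t+1}|\leq|\Pi_{t}|2^{|\mathcal{K}_{t}|},\qquad|\mathcal{K}_{t}|\leq2^{|\Pi_{t}|^{2}\eta^{-6}}.
\]
Fix $t\leq1/\eps$ with $\Phi(\Pi_{t})-\Phi(\Pi_{t+1})\leq\eps$, and write $\Pi_{t}=\{V_{1},\ldots,V_{k}\}$. Each round applies at most three exponentials to $\max\{|\Pi_{t}|,1/\eta\}$, and $\log(1/\eta)$ is polynomial in $1/\eps$. So, for small $\eps$,
\begin{equation}
k|\mathcal{K}_{t}|/\eta\leq\tow(3.5/\eps).\label{size}
\end{equation}

Choose $A_{1}\times\cdots\times A_{k}\in\mathcal{K}_{t}$ with probability proportional to its size. For $i\neq j$, put $x_{ij}=d(A_{i},A_{j})$, $y_{ij}=d(V_{i},V_{j})$ and
\[
D_{ij}=x_{ij}\log\frac{x_{ij}}{y_{ij}}+(1-x_{ij})\log\frac{1-x_{ij}}{1-y_{ij}}\geq0.
\]
A uniform point of the random set $A_{i}\times A_{j}$ is uniform in $V_{i}\times V_{j}$. Hence $\mathbb{E}x_{ij}=y_{ij}$ and $\mathbb{E}D_{ij}=\phi(y_{ij})-\mathbb{E}\phi(x_{ij})$. Since every $A_{i}$ is a union of parts of $\Pi_{t+1}$, the concavity of $\phi$ gives
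\[
\mathbb{E}\sum_{i\neq j}\frac{|V_{i}||V_{j}|}{n^{2}}D_{ij}\leq\Phi(\Pi_{t})-\Phi(\Pi_{t+1})\leq\eps.
\]
The sum exceeds $2\eps$ with probability at most $1/2$. The cylinder is irregular with probability at most $\eta$, and has relative size below $1/(4|\mathcal{K}_{t}|)$ with probability at most $1/4$. Fix a cylinder for which none of these happens; then $|A_{i}|\geq|V_{i}|/(4|\mathcal{K}_{t}|)$ for all $i$.

The standard inequality between relative entropy and Hellinger distance gives $D_{ij}\geq(\sqrt{x_{ij}}-\sqrt{y_{ij}})^{2}$, and likewise for the complementary densities. Therefore
\begin{equation}
y_{ij}\leq2x_{ij}+2D_{ij},\qquad1-y_{ij}\leq2(1-x_{ij})+2D_{ij}.\label{hel}
\end{equation}

We change $G$ in three stages. First, make $(V_{i},V_{j})$ empty if $x_{ij}<\eps$, and complete if $x_{ij}>1-\eps$. By (\ref{hel}), this takes at most $3\eps n^{2}$ changes. Second, call $V_{i}$ \emph{large} if $|V_{i}|\geq\eps n/k$. Make each large $V_{i}$ a clique if the witnesses of $A_{i}$ have densities at least $1/2$, and an independent set otherwise. Third, move all vertices of the other parts into one large part and make them twins of one of its vertices, keeping that part a clique or an independent set. Each of the last two stages takes at most $\eps n^{2}$ changes.

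If $G$ is $5\eps$-far, the resulting graph still has a copy of $H$. To each of its vertices, lying in the large part $V_{i}$ say, assign a different witness of $A_{i}$. As $\eta=\vartheta\zeta$, these $h$ sets are pairwise $\vartheta$-regular in $G$. Their densities are at least $\eps/2$ on the edges of $H$, and at most $1-\eps/2$ on the nonedges. By the usual counting lemma, the proportion of their transversals that induce $H$ in $G$ is at least $(\eps/2)^{h^{2}}-h^{2}\vartheta\geq\vartheta$. By (\ref{size}), the number of copies of $H$ in $G$ is thus at least
\[
\vartheta\left(\frac{\zeta\eps n}{4k|\mathcal{K}_{t}|}\right)^{h}>\frac{n^{h}}{\tow(4/\eps)},
\]
as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{test}.]
We use a standard indistinguishability argument; compare \cite{AS06}. Take $G_{n}$ and $c$ from Theorem \ref{th1}, and put $\delta=1/\tow(c/\eps)$. Suppose that a tester makes at most $q$ queries, and let $s=100q^{2}$. As $n$ is large, we may assume that $s\leq n$.

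Consider two random inputs on $[n]$. The first is a random relabelling of $G_{n}$. For the second, choose a random $s$-set $S\subset V(G_{n})$, map the elements of $[n]$ to $S$ uniformly and independently, and join two elements when their images are joined. The first input is $\eps$-far. The second is $H$-free unless $S$ contains a copy of $H$, which has probability at most $\delta s^{h}$.

Reveal the image of a vertex only when the tester first queries it. The two runs can be coupled to agree unless two queried vertices get the same image, which has probability at most $\binom{2q}{2}/s\leq1/50$. Hence $2/3-\delta s^{h}\leq1/3+1/50$. So $(100q^{2})^{h}\geq1/(4\delta)$, and $q\geq\tow(c/(2\eps))$ for small $\eps$.
\end{proof}

\subsection*{Concluding remarks}

1. Let $r$ be the coloring number of the class of $H$-free graphs, and let $S_{n}$ count the labelled graphs of order $n$ with at most $\rho n^{h}$ copies of $H$. Bollob\'{a}s and Nikiforov \cite{BN} showed that, for every $\xi>0$, some $\rho>0$ gives
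\[
\log_{2}S_{n}\leq(1-1/r+\xi)\binom{n}{2}
\]
for large $n$. By Theorem \ref{th1}, their deduction from Theorem A needs $1/\rho\geq\tow(c/\xi)$ for almost every $H$.

Nevertheless, $\rho$ can be taken polynomial in $\xi$. Alon, Balogh, Bollob\'{a}s and Morris \cite{ABBM} proved that the number $F_{m}$ of labelled $H$-free graphs of order $m$ satisfies $\log_{2}F_{m}\leq(1-1/r)\binom{m}{2}+O(m^{2-\nu})$ for some $\nu=\nu(H)\in(0,1)$. Choose uniformly one of the graphs counted by $S_{n}$. By symmetry, a fixed $m$-set contains a copy of $H$ with probability at most $\rho m^{h}$. So the graph it induces has entropy at most $1+\log_{2}F_{m}+\rho m^{h}\binom{m}{2}$ bits. Shearer's inequality \cite{CGFS} yields
\[
\log_{2}S_{n}\leq\left(1-1/r+O(m^{-\nu})+\rho m^{h}\right)\binom{n}{2},
\]
and we may take $m=\xi^{-O(1)}$ and $\rho=\xi/(2m^{h})$. The qualitative statement needs only the asymptotic value of $\log_{2}F_{m}$, which Saxton and Thomason \cite{ST} obtained without the Regularity Lemma.\medskip

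2. Our construction depends on rules that force edges to be present. It gives no information on the ordinary removal lemma, where deleting an edge never creates a forbidden subgraph.\medskip

3. Generic graphs are very large, and we have not tried to make them smaller. Some restriction on $H$ is needed: $1/\delta_{H}(\eps)$ is polynomial in $1/\eps$ for the path on four vertices \cite{AF}, and at most exponential in a power of $1/\eps$ for the $4$-cycle \cite{GS}. Which is the smallest graph that needs a tower?\medskip

4. It would be interesting to know whether the induced removal lemma for $3$-uniform hypergraphs needs an iterated tower function.

\end{document}
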